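# Generic bounded potentials have zero-measure spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila and Damanik asked whether the essential spectrum of a discrete Schrödinger operator with a generic potential in $\ell^\infty(\mathbb Z)$ has zero Lebesgue measure. We show that it does. In fact the spectrum has Hausdorff dimension zero, and its logarithmic dimension is $1$, the smallest value possible. The same holds for a generic continuous sampling function over any homeomorphism without periodic points of a totally disconnected compact space. There is no assumption on entropy, minimality or invariant measures.

## 1. Introduction

For a bounded $V:\mathbb Z\to\mathbb R$, let
$$(H_V\psi)(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)\qquad\text{on }\ell^2(\mathbb Z).$$
Let $T$ be a homeomorphism of a compact Hausdorff space $X$, and let $f\in C(X)$ be real-valued. Write $H_{f,x}$ for the operator with potential $f(T^nx)$, and $\Sigma_f$ for the closure of $\bigcup_x\operatorname{spec}H_{f,x}$. *Generic* means true on a dense $G_\delta$ set for the supremum norm.

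### Previous results

Avila and Damanik [AD26] proved that for generic $V\in\ell^\infty(\mathbb Z)$ the spectrum is pure point and the essential spectrum is a Cantor set. They asked whether this set has zero measure, adding that they had no informed guess.

The parallel dynamical problem, formulated in [DL22], is to find conditions on $(X,T)$ under which $\Sigma_f$ generically has zero measure. The main known results are these.

- Avila [A] proved this for limit-periodic potentials, where the Hausdorff dimension is also generically zero.
- Damanik and Lenz [DL22], building on [DL06], proved it for aperiodic subshifts satisfying Boshernitzan's condition.
- For almost every translation of $\mathbb T^2$, Chaika, Damanik, Fillman and Gohlke [CDFG] uniformly approximated every continuous function by finite-valued functions with zero-measure spectrum.

All these systems are uniquely ergodic and have zero entropy. In the opposite direction, for every non-atomic ergodic measure on a compact metric space, a dense set of $f$ has almost sure spectrum equal to a finite union of intervals [AD25].

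### New results

Put $h_p(t)=(\log 1/t)^{-p}$. Call a compact set $K\subset\mathbb R$ *$p$-null* if it has finite covers by open intervals $I_j$, of length less than $1/e$, with $\sum_j h_p(|I_j|)$ arbitrarily small. The *logarithmic dimension* of $K$ is $\inf\{p>0:K\text{ is }p\text{-null}\}$. A set of finite logarithmic dimension has Hausdorff dimension zero, and hence Lebesgue measure zero.

**Theorem 1.** For generic $V\in\ell^\infty(\mathbb Z)$, the spectrum of $H_V$ has logarithmic dimension $1$. In particular, it has zero Lebesgue measure and zero Hausdorff dimension. No bounded potential has spectrum of logarithmic dimension less than $1$.

**Theorem 2.** Let $X$ be a totally disconnected compact Hausdorff space, and suppose $T$ has no periodic points. For generic $f\in C(X)$, the set $\Sigma_f$ and all the sets $\operatorname{spec}H_{f,x}$ have logarithmic dimension $1$.

If $T$ has a periodic point, then $\Sigma_f$ contains an interval for every $f$. So Theorem 2 solves the dynamical problem completely for totally disconnected spaces. It covers every infinite minimal subshift, including those of positive entropy.

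Both theorems follow from a density statement.

**Theorem 3.** Let $(X,T)$ be as in Theorem 2, and let $p>1$. For a dense set of $f\in C(X)$ there are $\lambda\in C(X)$ and $C,c>0$ such that:

1. every $H_{f,x}$ has an orthonormal basis $(\phi_{x,i})_{i\in\mathbb Z}$ of eigenvectors, with eigenvalues $\lambda(T^ix)$ and $|\phi_{x,i}(n)|\le Ce^{-c|n-i|}$;
2. $\Sigma_f=\lambda(X)$, and this set is $p$-null.

Uniform localization as in (1) was known for special potentials, such as the large-coupling limit-periodic examples of [P, DG]. Density of almost sure localization is announced in [AD25].

**Corollary 4.**

(a) For every aperiodic invertible measure-preserving map of a standard probability space, a generic $f\in L^\infty$ gives, almost surely, a spectrum of logarithmic dimension $1$.

(b) For every $d$ and every minimal translation of $\mathbb T^d$, a generic Riemann integrable sampling function gives a spectrum of logarithmic dimension $1$ at every phase.

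Unlike those in [CDFG], the functions in (b) need not be finite-valued. We do not settle the question for generic *continuous* functions on a torus.

### Method

The scheme resembles that of Cyr and Kra [CK]. They exploit the fact that Boshernitzan's condition only constrains a sparse sequence of scales. They alternate stages with linearly many words and stages with very many words, and each stage preserves what was achieved at earlier scales.

A small uniform perturbation cannot in general make the number of words small. Our alternation acts on local *eigenvalues* instead.

- A *pinning* stage moves one class of eigenvalues onto a grid whose size is nearly linear in the current scale.
- A *spreading* stage uses a far smaller perturbation to make eigenvalues distinct over a far longer range. This keeps eigenvectors localized, so that another class can be pinned.

A fixed finite number of classes suffices. Each is pinned infinitely often, which is enough because a Hausdorff measure can be estimated along a subsequence of scales.

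No theorem of [CK] is used. The changes of basis are in the spirit of Craig [C] and Pöschel [P]. The only non-elementary results used without proof are the Wegner and Minami estimates.

## 2. Preliminaries

In Sections 2–6, $(X,T)$ is as in Theorem 2. Locally constant functions are dense in $C(X)$, and each takes finitely many values.

### Markers and local rules

The following marker lemma goes back to Krieger.

**Lemma 5.** For each $n$ there is a clopen set $M$ such that the gaps between consecutive visits of any orbit to $M$ lie in $[n,2n)$.

*Proof.* Cover $X$ by clopen sets $A_1,\dots,A_k$ with $A_i\cap T^jA_i=\emptyset$ for $0<j<n$. Put $M_1=A_1$ and
$$M_{i+1}=M_i\cup\Big(A_{i+1}\setminus\bigcup_{|j|<n}T^jM_i\Big).$$
Visits to $M=M_k$ are at least $n$ apart, and every time is at distance less than $n$ from a visit. ∎

The visits cut $\mathbb Z$, along each orbit, into intervals. We will make choices along orbits by *local rules*: each choice depends only on the values of finitely many locally constant functions within a bounded distance. Up to translation there are finitely many situations, and we fix one choice for each. The outcome is again locally constant on $X$.

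### An algebra of matrices

For $\sigma\ge0$, let $\mathcal A_\sigma$ consist of the families of real matrices $A_x(i,j)=a_{j-i}(T^ix)$ with $a_k\in C(X)$ and
$$\|A\|_\sigma=\sum_{k\in\mathbb Z}e^{\sigma|k|}\|a_k\|_\infty<\infty .$$
This is a unital Banach algebra, and $\|A_x\|\le\|A\|_\sigma$. In any row or column, the entries at distance at least $w$ from the diagonal have absolute sum at most $e^{-\sigma w}\|A\|_\sigma$.

We identify functions with diagonal matrices and write $[A]=a_0$. The family $H_f=(H_{f,x})_x$ lies in every $\mathcal A_\sigma$.

A function $\lambda$ is *$(D,\delta)$-separated* if $|\lambda(T^kx)-\lambda(x)|\ge\delta$ for all $x$ and all $0<|k|\le D$.

### Random potentials on an interval

Let $H_\Lambda$ be the restriction of a Schrödinger operator to a finite interval $\Lambda$. Suppose its potential is $v=a+\omega$, where $a$ is deterministic and the $\omega(k)$ are independent and uniform on $[-\tau,\tau]$.

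The Wegner and Minami estimates hold for arbitrary $a$ [CGK, §§1–2]. For Borel sets $W$ and intervals $I$, they give
$$\mathbb P(\operatorname{spec}H_\Lambda\cap W\ne\emptyset)\le\frac{|\Lambda||W|}{2\tau},\tag{1}$$
$$\mathbb P(H_\Lambda\text{ has at least two eigenvalues in }I)\le\Big(\frac{|\Lambda||I|}{2\tau}\Big)^2.\tag{2}$$

We also need a version of the Kunz–Souillard estimate [KS] that is uniform in $a$.

**Lemma 6.** Given $L,\tau>0$, there are $C,\gamma>0$ with the following property. If $\Lambda=[1,n]$, $n\ge2$ and $\|a\|_\infty\le L$, then the normalized eigenvectors $\psi_j$ of $H_\Lambda$ satisfy
$$\mathbb E\sum_j|\psi_j(1)\psi_j(n)|\le Ce^{-3\gamma n}.$$

*Proof.* Let $r$ be the uniform density on $[-\tau,\tau]$. Fix $v_1,\dots,v_{n-1}$ and put $t_1=E-v_1$ and $t_k=E-v_k-1/t_{k-1}$. With finitely many exceptions, $E$ is an eigenvalue exactly when $v_n=E-1/t_{n-1}$, and its eigenvector then has $\psi(k+1)/\psi(k)=t_k$. The eigenvalues satisfy $\partial E_j/\partial v_n=\psi_j(n)^2>0$. Changing variables from $v_n$ to $E_j$ gives
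$$\int r(v_n-a_n)\sum_j|\psi_j(1)\psi_j(n)|\,dv_n=\int_{|E|\le L+\tau+2}\frac{r(E-a_n-1/t_{n-1})}{|t_1\cdots t_{n-1}|}\,dE .$$

On $L^2(\mathbb R)$, let $G$ be convolution with $r$, and let $J$ be the unitary operator $(J\varphi)(t)=|t|^{-1}\varphi(-1/t)$. Put $(G_k\varphi)(y)=(G\varphi)(y+E-a_k)$ and $\varphi_*(y)=r(y+E-a_n)$. The expectation of the last integrand is
$$(G_1JG_2J\cdots G_{n-1}J\varphi_*)(0).$$
Translations commute with $G$, so this is at most $\|r\|_2^2\,\kappa^{\lfloor (n-2)/2\rfloor}$, where $\kappa=\|GJG\|\le1$. It remains to show that $\kappa<1$.

Suppose $\|\chi_k\|\le1$ and $\|G\chi_k\|\to1$. The Fourier multiplier of $G$ has modulus bounded away from $1$ outside any neighbourhood of $0$. Hence the Fourier mass of $\chi_k$ concentrates at $0$. The part of $\chi_k$ with frequencies in $[-s,s]$ has supremum $O(\sqrt s)$. It follows that both $\chi_k$ and $G\chi_k$ tend to $0$ in $L^2[-1,1]$.

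If $\kappa=1$, choose unit vectors $\varphi_k$ with $\|GJG\varphi_k\|\to1$. Apply the preceding observation to $\varphi_k$ and to $JG\varphi_k$. We get
$$\|G\varphi_k\|^2=\|G\varphi_k\|_{L^2[-1,1]}^2+\|JG\varphi_k\|_{L^2[-1,1]}^2\to0,$$
a contradiction. ∎

## 3. Perturbations that are good in every box

A random perturbation is good in most places. We need one that is good everywhere and continuous on $X$.

Use Lemma 5 to cut each orbit into *blocks* with lengths in $[\ell,2\ell)$. Number them consecutively by $b\in\mathbb Z$. The *box* $\Lambda_b$ is the union of blocks $b$ and $b+1$. Every interval of at most $\ell$ sites lies in a box.

Let $\omega_b$ denote the restriction of a perturbation to block $b$. Probabilities refer to independent uniform values in $[-\tau,\tau]$.

**Lemma 7.**

(a) Suppose a local rule assigns to each box a Borel "bad" event, depending only on $(\omega_b,\omega_{b+1})$ and having probability at most $1/16$. Then there is a locally constant $\omega:X\to[-\tau,\tau]$ for which no bad event occurs on any orbit.

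(b) Let $f$ be locally constant, $n\ge2$, and $0<\delta\le10^{-5}\tau/(\ell^3n)$. Let $S_b$ be the spectrum of the restriction of $H_{f+\omega,x}$ to $\Lambda_b$. There is a locally constant $\omega:X\to[-\tau,\tau]$ such that, on every orbit,
$$\operatorname{dist}(S_b,S_{b'})>\delta\qquad\text{whenever }2\le|b-b'|\le n.$$

*Proof.* In part (a), take $n=2$. Apply Lemma 5 to the first return map to the set of block beginnings. This selects *anchor* blocks, whose consecutive indices differ by a number in $[10n,20n)$.

We fix the variables in two phases. For consecutive anchors $a<a'$:

- phase one fixes $\omega_a,\dots,\omega_{a+4n}$, from left to right;
- phase two fixes $\omega_{a+4n+1},\dots,\omega_{a'-1}$, from left to right.

Each choice will consult only blocks within $n+1$ of the current block. Different runs in the same phase therefore do not interact. The runs have bounded length, so the procedure is a local rule.

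**(a)** We maintain two conditions. If exactly one variable of a box is fixed, its bad event has conditional probability at most $1/4$. If both are fixed, the event does not occur.

A new variable belongs to two boxes. Each excludes a set of values of probability at most $1/4$, either by Markov's inequality or by the first condition. So a permissible value exists.

**(b)** Call $b,b'$ *neighbours* if $2\le|b-b'|\le n$. Let $S_b^\delta$ be the closed $\delta$-neighbourhood of $S_b$. Its measure is at most $8\ell\delta$.

Call box $b$ *closing* if $b+1$ is an anchor, and *ordinary* otherwise. In an ordinary box $\omega_b$ is fixed first. In a closing box $\omega_{b+1}$ is fixed first, and we then define
$$Z_b=\Big\{E:\ \mathbb P(E\in S_b^\delta\mid\omega_{b+1})>\frac1{80\ell n}\Big\}.$$
By Fubini's theorem, $|Z_b|\le640\ell^2n\delta$.

For an ordinary box $b$, let $W_b$ be the union of:

- the set $Z_{b'}$ for a closing neighbour $b'$, of which there is at most one;
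- the sets $S_{b'}^\delta$ for ordinary neighbours $b'$ both of whose variables are fixed before $\omega_b$.

An anchor variable is fixed before all other variables within $n+1$ of it. So $W_b$ is known before $\omega_b$ is chosen. Also $|W_b|\le656\ell^2n\delta$, and (1) gives
$$\mathbb P(S_b\cap W_b\neq\emptyset)\le1312\,\ell^3n\delta/\tau\le1/16.$$

When choosing $\omega_b$, we require:

1. if box $b-1$ is ordinary, that $S_{b-1}\cap W_{b-1}=\emptyset$;
2. if box $b$ is ordinary, that $\mathbb P(S_b\cap W_b\ne\emptyset\mid\omega_b)\le1/4$;
3. if box $b$ is closing, that $S_b^\delta\cap S_{b'}=\emptyset$ for all neighbours $b'$.

Requirement 1 fails with probability at most $1/4$, by requirement 2 for $\omega_{b-1}$. Requirement 2 fails with probability at most $1/4$, by Markov's inequality.

In requirement 3, all neighbours are ordinary and already have both variables fixed. Their spectra contain at most $8\ell n$ points in total. By requirement 1, none of these points lies in $Z_b$. So requirement 3 fails with probability at most $1/10$. Thus a permissible value of $\omega_b$ always exists.

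Of two ordinary neighbours, one has both variables fixed before either variable of the other. Requirement 1 therefore separates their spectra. Requirement 3 handles the remaining pairs. ∎

## 4. A first approximate diagonalization

**Proposition 8.** Let $f$ be locally constant, $\varepsilon>0$ and $0<\theta<1/10$. For all large $N$, with $D_0=\lceil N^{10/\theta}\rceil$, there are $f_0,\lambda_0\in C(X)$ and $U_0,R_0\in\mathcal A_{1/N}$ such that $\|f_0-f\|_\infty\le\varepsilon$,
$$U_0^{-1}H_{f_0}U_0=\lambda_0+R_0,\qquad \|U_0^{\pm1}\|_{1/N}\le N^2/2,\qquad\|R_0\|_{1/N}\le D_0^{-4},$$
and $\lambda_0$ is $(D_0,D_0^{-3})$-separated.

*Proof.* Put $\delta_0=D_0^{-3}$. Take $\gamma$ from Lemma 6, with $\tau=\varepsilon$ and $L>\|f\|_\infty$. Cut the orbits into *cells* with lengths in $[N,2N)$. Separately, form boxes as in Section 3 with $\ell=10D_0$.

**Choice of $f_0$.** For the potential $f+\omega$, call a box $\Lambda$ bad if either:

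- for some cell $I=[y,z]\subset\Lambda$, a normalized eigenvector of $H_I$ has $|\psi(y)\psi(z)|>e^{-2\gamma N}$; or
- $H_\Lambda$ has two eigenvalues within $4\delta_0$ of each other.

The first event has probability $O(D_0e^{-\gamma N})$, by Lemma 6. For the second, apply (2) to $O(1/\delta_0)$ overlapping intervals of length $8\delta_0$. This bounds its probability by $O(\delta_0D_0^2)$. Both bounds tend to zero as $N\to\infty$. Lemma 7(a) gives a locally constant $f_0=f+\omega$ with no bad box. Write $H=H_{f_0,x}$.

**The basis.** For a cell $I=[y,z]$, let $F_I^-$ be spanned by the normalized eigenvectors of $H_I$ with $|\psi(z)|\le e^{-\gamma N}$. Let $F_I^+$ be spanned by the others, which satisfy $|\psi(y)|\le e^{-\gamma N}$.

Let $I'$ be the next cell, and let $(e_n)$ be the standard basis. Let $u_I$ be the projection of $e_z$ onto $F_I^+$, and $v_I$ the projection of $e_{z+1}$ onto $F_{I'}^-$. Then
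$$\|e_z-u_I\|,\ \|e_{z+1}-v_I\|\le\sqrt{2N}e^{-\gamma N}.$$
Define
$$\widetilde H=\bigoplus_IH_I+\sum_I\big(u_Iv_I^{\mathsf T}+v_Iu_I^{\mathsf T}\big).$$
The difference $H-\widetilde H$ is a sum of terms, each acting on one $\ell^2(I\cup I')$. Grouping alternate terms gives $\|H-\widetilde H\|\le8\sqrt{2N}e^{-\gamma N}$.

The spaces $F_I^+\oplus F_{I'}^-$ form an orthogonal decomposition of $\ell^2(\mathbb Z)$, and each is invariant under $\widetilde H$. By a local rule, choose a real orthonormal eigenbasis in each. Label its vectors by the last $\dim F_I^+$ sites of $I$ and the first $\dim F_{I'}^-$ sites of $I'$. Every site is used exactly once.

Let $U_0$ be the orthogonal matrix with these columns. Put $\lambda_0=U_0^{-1}\widetilde HU_0$ and $R_0=U_0^{-1}(H-\widetilde H)U_0$. The matrices $U_0^{\pm1}$ vanish at distance at least $4N$ from the diagonal, and $R_0$ vanishes at distance at least $12N$. Hence
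$$\|U_0^{\pm1}\|_{1/N}=O(N),\qquad\|R_0\|_{1/N}=O(N^{3/2}e^{-\gamma N}).$$
This gives the stated norm bounds for large $N$.

**Separation.** Suppose $0<|i-j|\le D_0$ and $|\lambda_0(T^jx)-E|<\delta_0$, where $E=\lambda_0(T^ix)$. Columns $i$ and $j$ of $U_0$ are supported in a common box $\Lambda$. On their two-dimensional span,
$$\|(H_\Lambda-E)u\|\le(\delta_0+\|R_0\|_0)\|u\|\le2\delta_0\|u\|.$$
By min–max, $H_\Lambda$ has two eigenvalues in $[E-2\delta_0,E+2\delta_0]$. So $\Lambda$ is bad, a contradiction. ∎

## 5. A normal form

**Lemma 9.** Let $\lambda$ be $(D,\delta)$-separated with $\delta\le1$, and let $0<\beta\le1/10$. To each $P$ with $\|P\|_\sigma\le\beta\delta$ one can assign $Y,R'\in\mathcal A_\sigma$ and $\mu(P)\in C(X)$ such that
$$(1+Y)^{-1}(\lambda+P)(1+Y)=\lambda+\mu(P)+R',$$
$$\|Y\|_\sigma\le2\beta,\qquad\|\mu(P)\|_\infty\le2\|P\|_\sigma,\qquad\|R'\|_{\sigma-\eta}\le e^{-\eta D}\quad(0\le\eta\le\sigma).$$
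Moreover, the map $P\mapsto\mu(P)-[P]$ is $4\beta$-Lipschitz.

*Proof.* Let $\Pi$ retain the diagonals with $0<|k|\le D$. By separation, the map $\mathcal L Y=\lambda Y-Y\lambda$ is invertible on the range of $\Pi$, with $\|\mathcal L^{-1}\|\le1/\delta$. On the ball $\|Y\|_\sigma\le2\beta$ in that range, define
$$\Phi_P(Y)=\mathcal L^{-1}\big(Y[P+PY]-\Pi(P+PY)\big).$$
Then $\|\Phi_P(Y)\|_\sigma\le\beta(1+2\beta)^2\le2\beta$. The Lipschitz constant in $Y$ is at most $2\beta(1+2\beta)\le0.24$, and that in $P$ is at most $1.44/\delta$. So there is a unique fixed point $Y$, and it is $(2/\delta)$-Lipschitz in $P$.

Put $\mu(P)=[P+PY]$. It has the stated bound, and $\mu(P)-[P]=[PY]$ has Lipschitz constant at most $2\beta+\beta\delta\cdot2/\delta=4\beta$.

The fixed point equation gives
$$(\lambda+P)(1+Y)=(1+Y)(\lambda+\mu(P))+Q,$$
where $Q$ is the part of $P+PY$ on the diagonals with $|k|>D$. Thus $R'=(1+Y)^{-1}Q$ satisfies $\|R'\|_{\sigma-\eta}\le\frac32\|P\|_\sigma e^{-\eta D}\le e^{-\eta D}$. ∎

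## 6. Proof of Theorem 3

It suffices to approximate a locally constant $f$ to within $2\varepsilon$, for arbitrary $\varepsilon>0$. Choose $\theta\in(0,1/10)$ with
$$p(1-3\theta)>1+2\theta.\tag{3}$$

### Parameters

Take $N$ large and apply Proposition 8. Put $B=N^2$, $\sigma_0=1/N$ and $\delta_0=D_0^{-3}$. For $m\ge0$, define
$$D_{m+1}=\lceil\exp(D_m^{1-2\theta})\rceil,\qquad\delta_{m+1}=D_{m+1}^{-1-\theta},\qquad\eta_m=D_m^{-\theta},\qquad\sigma_{m+1}=\sigma_m-2\eta_m,$$
$$\zeta_m=\eta_m\delta_m,\qquad\beta_m=7B^2\eta_m,\qquad\tau_m=\exp(-D_m^{1-3\theta}),\qquad\rho_m=\exp(-D_m^{1-\theta}).$$
Here $\zeta_m$ will be the grid spacing, $\tau_m$ the size of the spreading perturbation, and $\rho_m=e^{-\eta_mD_m}$ the size of the remainder.

For large $N$, we have $\sum_m\eta_m\le2N^{-10}$. Hence $\sigma_m\ge1/(2N)$ and $\sum_m\beta_m\le14N^{-6}$. We also have, for all $m$,
$$10B^2\rho_m\le\zeta_{m+1}\le\delta_{m+1}\le\tau_m\le\zeta_m\le\delta_m/2,\tag{4}$$
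$$5\delta_{m+1}\le10^{-5}\tau_m/(D_m^3D_{m+1}).\tag{5}$$
To check these, take logarithms. Use $B^2\le D_m$ and the fact that each of $\log D$, $D^{1-3\theta}$, $D^{1-2\theta}$, $D^{1-\theta}$ is negligible compared with the next as $D\to\infty$.

Apply Lemma 5 with $n=2N^2+1$. Partition $X$ according to the time since the last visit to the marker set. This gives nonempty clopen classes $X_0,\dots,X_{K-1}$, such that visits to any one class are more than $2N^2$ apart. This partition stays fixed throughout.

### Induction hypothesis

We construct $f_m,U_m,\lambda_m,R_m$ with
$$U_m^{-1}H_{f_m}U_m=\lambda_m+R_m,\qquad\|R_m\|_{\sigma_m}\le\zeta_m,\qquad\lambda_m\ \text{is }(D_m,\delta_m)\text{-separated}.\tag{6}$$
Proposition 8 gives this for $m=0$.

Step $m$ multiplies $U_m$ on the right by two factors $1+Y$, each with $\|Y\|\le2\beta_m$ in the weighted norm then in use. The weights decrease, and $\prod_m(1-2\beta_m)^{-2}\le2$. Hence every conjugating matrix below, and its inverse, has norm at most $B$.

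Assume (6), and drop the index $m$ from the notation.

### Pinning

Let $A=X_k$, where $k\equiv m\pmod K$. For $s\in C(A)$, define $g_s\in C(X)$ by
$$g_s(T^jx)=s(x)\qquad(x\in A,\ |j|\le N^2),$$
and $g_s=0$ elsewhere. The sets $T^jA$ involved are disjoint and clopen, so this is well defined.

For $x\in A$ we have
$$[U^{-1}g_sU](x)-s(x)=\sum_{|j|>N^2}U_x^{-1}(0,j)\big(g_s(T^jx)-s(x)\big)U_x(j,0).$$
Consequently,
$$\big\|[U^{-1}g_sU]|_A-s\big\|_\infty\le2B^2e^{-N/2}\|s\|_\infty\le\tfrac14\|s\|_\infty.\tag{7}$$

For $\|s\|_\infty\le6\zeta$, put $P_s=R+U^{-1}g_sU$. Then $\|P_s\|_\sigma\le7B^2\zeta=\beta\delta$, so Lemma 9 applies. Define
$$F(s)=\mu(P_s)|_A-s.$$
By (7) and Lemma 9, $F$ has Lipschitz constant at most
$$\tfrac14+4\beta B^2\le\tfrac14+28N^{-2}\le\tfrac12.$$
Also $\|F(0)\|_\infty\le2\zeta$.

Choose a locally constant $\nu:A\to\zeta\mathbb Z$ with $|\nu-\lambda|\le\zeta$ on $A$. The map $s\mapsto\nu-\lambda|_A-F(s)$ is a contraction of the ball $\|s\|_\infty\le6\zeta$ into itself. At its fixed point, $\lambda+\mu(P_s)=\nu$ on $A$.

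For this $s$, put $f'=f_m+g_s$, $\lambda'=\lambda+\mu(P_s)$ and $U'=U(1+Y)$. Then
$$U'^{-1}H_{f'}U'=\lambda'+R',\qquad\|R'\|_{\sigma-\eta}\le\rho,$$
$$\lambda'(A)\subset\zeta\mathbb Z,\qquad\|\lambda'-\lambda\|_\infty\le2\beta\delta\le\delta/8.\tag{8}$$

### Spreading

Choose a locally constant $\tilde f$ with $\|\tilde f-f'\|_\infty\le\delta_{m+1}$. Apply Lemma 7(b) to $\tilde f$, with perturbation size $\tau$, with $\ell=\lfloor D/6\rfloor$ and $n=D_{m+1}$, and with separation $5\delta_{m+1}$. This is allowed by (5). Let $\omega$ and $S_b$ be the resulting perturbation and box spectra. Set $f_{m+1}=f'+\omega$.

The function $\lambda'$ is $(D,\delta/2)$-separated. By (4), the matrix $P=R'+U'^{-1}\omega U'$ satisfies
$$\|P\|_{\sigma-\eta}\le2B^2\tau\le\beta\delta/2.$$
A second application of Lemma 9 gives $U_{m+1},\lambda_{m+1},R_{m+1}$ satisfying the identity in (6), with
$$\|R_{m+1}\|_{\sigma_{m+1}}\le\rho\le\zeta_{m+1},\qquad\|\lambda_{m+1}-\lambda'\|_\infty\le4B^2\tau\le\delta/8.\tag{9}$$

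It remains to check separation. Fix $x$, and write $H=H_{f_{m+1},x}$ and $E_i=\lambda_{m+1}(T^ix)$.

If $0<|i-j|\le D$, then (8) and (9) give $|E_i-E_j|\ge\delta/2\ge\delta_{m+1}$.

For longer distances, we compare $E_i$ with a box spectrum. Let $u$ be column $i$ of $(U_{m+1})_x$. Then $\|u\|\ge1/B$ and $\|(H-E_i)u\|\le B\rho$. Choose a box $\Lambda=\Lambda_b$ containing all sites within $D/20$ of $i$. Since $D^\theta\ge N^{10}$,
$$\|1_{\Lambda^c}u\|\le Be^{-D/(40N)}\le B\rho.$$
It follows that $\|1_\Lambda u\|\ge1/(2B)$ and $\|(H_\Lambda-E_i)1_\Lambda u\|\le3B\rho$. So $E_i$ is within $6B^2\rho\le\delta_{m+1}$ of $\operatorname{spec}H_\Lambda$. By the choice of $\tilde f$,
$$\operatorname{dist}(E_i,S_b)\le2\delta_{m+1}.$$

Now let $D<|i-j|\le D_{m+1}$, and choose a box $\Lambda_{b'}$ for $j$ in the same way. Three consecutive blocks have fewer than $6\ell\le D$ sites, so $|b-b'|\ge2$. Also $|b-b'|\le|i-j|/\ell+2\le D_{m+1}$. Lemma 7(b) therefore gives
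$$|E_i-E_j|\ge5\delta_{m+1}-4\delta_{m+1}=\delta_{m+1}.$$
This completes the induction.

### The limit

The total change after $f_0$ is at most $\sum_m(6\zeta_m+\tau_m)\le14N^{-10}<\varepsilon$. So $f_m\to f_\infty$, with $\|f_\infty-f\|_\infty\le2\varepsilon$.

The matrices $U_m^{\pm1}$ converge in $\mathcal A_{1/(2N)}$, because $\sum_m\beta_m<\infty$. The functions $\lambda_m$ converge uniformly, because $\|\lambda_{m+1}-\lambda_m\|_\infty\le\delta_m/4$. In the limit,
$$U_\infty^{-1}H_{f_\infty}U_\infty=\lambda_\infty,\qquad\|U_\infty^{\pm1}\|_{1/(2N)}\le B.$$
In particular, $\Sigma_{f_\infty}=\lambda_\infty(X)$.

The columns of $(U_\infty)_x$ are linearly independent eigenvectors with dense span, each of norm at least $1/B$. Eigenvalues of a Schrödinger operator on $\ell^2(\mathbb Z)$ are simple, by constancy of the Wronskian. So the columns are orthogonal. Normalizing them proves part (1), with $C=B^2$ and $c=1/(2N)$.

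For part (2), fix $k$ and let $m\ge1$ satisfy $m\equiv k\pmod K$. Let $\lambda_m'$ be the function produced by the pinning stage of step $m$. By (4) and (9),
$$\|\lambda_\infty-\lambda_m'\|_\infty\le4B^2\tau_m+\sum_{j>m}\delta_j/4\le5B^2\tau_m.$$
By (8), the bounded set $\lambda_\infty(X_k)$ lies within $5B^2\tau_m$ of $\zeta_m\mathbb Z$. It is therefore covered by $O(1/\zeta_m)=O(D_m^{1+2\theta})$ open intervals of length $12B^2\tau_m$. The $h_p$-sum of this cover is
$$O\Big(D_m^{1+2\theta}\big(D_m^{1-3\theta}-\log(12B^2)\big)^{-p}\Big).$$
By (3), this tends to zero as $m\to\infty$. So each of the finitely many sets $\lambda_\infty(X_k)$ is $p$-null, and so is their union. ∎

## 7. Proofs of the remaining statements

**The lower bound.** This is a form of the known fact that the spectrum has positive capacity; see [DF].

Let $V$ be bounded, and put $L=4+2\|V\|_\infty$. Cover $\operatorname{spec}H_V$ by intervals $I_1,\dots,I_J$ of length less than $1/e$, each containing a point $E_j$ of the spectrum. Put $S=\sum_jh_1(|I_j|)$ and
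$$q(E)=\prod_j(E-E_j)^{\lceil nh_1(|I_j|)\rceil}.$$
On the spectrum, $|q|\le e^{-n}L^{nS+J}$. Since $q$ is monic, $\langle e_{\deg q},q(H_V)e_0\rangle=1$, so $\|q(H_V)\|\ge1$. Letting $n\to\infty$ gives $S\ge1/\log L$. Hence the spectrum is not $p$-null for any $p\le1$.

**Proof of Theorem 2.** For $j,k\ge1$, let $\mathcal O_{j,k}$ be the set of $f$ for which $\Sigma_f$ has a finite cover by open intervals of length less than $1/e$ with $h_{1+1/k}$-sum less than $1/j$.

This set is open, because $\Sigma_g$ lies within $\|f-g\|_\infty$ of the compact set $\Sigma_f$. It is dense by Theorem 3. For $f\in\bigcap_{j,k}\mathcal O_{j,k}$, the set $\Sigma_f$ has logarithmic dimension at most $1$. The lower bound applies to each $\operatorname{spec}H_{f,x}\subset\Sigma_f$. ∎

**Proof of Theorem 1 and Corollary 4.** Let $S$ be a bijection of a set $\Omega$. Let $\mathfrak B$ be an invariant Boolean algebra of subsets of $\Omega$, possibly taken modulo null sets.

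By Stone duality, the uniform closure of the $\mathfrak B$-simple functions is isometrically isomorphic, as an ordered algebra, to $C(X)$ for a totally disconnected compact Hausdorff space $X$. The map $S$ induces a homeomorphism $T$ of $X$. It has no periodic points provided that

$(*)$ for each $n\ge1$, $\Omega$ is a finite union of sets $A\in\mathfrak B$ with $S^nA\cap A=\emptyset$.

For Theorem 1, take the shift on $\mathbb Z$ and the algebra of all subsets. Then $C(X)=\ell^\infty(\mathbb Z)$, and the residue classes modulo $n+1$ give $(*)$.

For Corollary 4(b), take the Jordan measurable subsets of $\mathbb T^d$. Small cubes give $(*)$. Here $C(X)$ is the space of Riemann integrable functions. Indeed, that space is uniformly closed, and for any such function $g$ the set $\{g>t\}$ is Jordan measurable for all but countably many $t$.

In both cases, each point of $\Omega$ defines a point of $X$ with the same potential. Theorem 2 gives the conclusion.

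For Corollary 4(a), take the measure algebra, so that $C(X)=L^\infty$. The space is standard and $S$ is aperiodic. So, up to a null set, $\Omega$ has a countable measurable partition into sets $A$ with $S^nA\cap A=\emptyset$. Process these sets in order, giving each point the least of three colours not already given to its images under $S^{\pm n}$. This proves $(*)$.

Let $d=\operatorname{dist}(E,\Sigma_f)$, and let $\psi$ be finitely supported. The inequality $\|(H_{f,x}-E)\psi\|^2\ge d^2\|\psi\|^2$ is an inequality in $C(X)$, so it holds almost everywhere on $\Omega$. Taking $E$ and the entries of $\psi$ rational shows that the spectrum is almost surely contained in $\Sigma_f$. Theorem 2 and the lower bound finish the proof. ∎
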